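# Small cancellation groups with property (T), and the sharpness of the constant 1/6

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every λ > 1/6 we construct an infinite hyperbolic group with Kazhdan's property (T) that has a finite classical C′(λ) presentation. We do the same for C′(λ)–T(4) with any λ > 1/4, and for C(p)–T(4) with any p. So the constants in Wise's cubulation theorem are optimal, and no condition C(p) implies cubulability. The constant in the Martin–Steenbock theorem on free products is also optimal.

## 1. Introduction

A group is *cubulable* if it acts properly and cocompactly on a CAT(0) cube complex. Wise [Wi] proved that groups with a finite C′(1/6) or C′(1/4)–T(4) presentation are cubulable. They therefore have the Haagerup property [NR] and are linear over ℤ [Ag, HW]. Martin and Steenbock [MS] proved that a quotient of a free product of finitely many cubulable groups by finitely many C′(1/6) relators is cubulable.

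Classical small cancellation theory works under the weaker hypotheses C(6) and C(4)–T(4). Whether cubulation extends to them is a problem that goes back to [Wi]. The best previous negative result is due to Munro and Petyt [MP], who found a C(6) group that is not cubulable. Their group is virtually special and not hyperbolic, so it still acts freely on a CAT(0) cube complex. They record as open whether there is a p for which all C(p) groups are cubulable.

Infinite groups with property (T) were known under C(3)–T(6) [CMS] and under *graphical* small cancellation conditions [Gro, OW]. Random groups acquire property (T) only at density 1/4 [As, Op], where C(6) has already failed. To our knowledge, no infinite classical C(6) or C(4)–T(4) group with property (T) was known.

**Theorem A.** *Let d ≥ 1, and let 𝒞 be one of the following conditions:*

- *(a) C′(λ), for some λ > 1/6;*
- *(b) C′(λ) and T(4), for some λ > 1/4;*
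- *(c) C(p) and T(4), for some p.*

*There is a finite aspherical presentation satisfying 𝒞 whose group G is infinite, torsion-free and hyperbolic, and has property (T). Moreover, G fixes a point whenever it acts isometrically on a Hadamard manifold of any finite dimension, or on a complete CAT(0) space of dimension at most d.*

**Corollary B.** *For λ > 0 the following are equivalent.*

1. *λ ≤ 1/6.*
2. *Every group with a finite C′(λ) presentation is cubulable.*
3. *Every such group has the Haagerup property.*
4. *Every such group embeds in some $GL_n(\mathbb Z)$.*
5. *No such group is infinite and has property (T).*

*The same holds for C′(λ)–T(4), with 1/4 in place of 1/6. For C(p)–T(4) presentations, statements 2–5 fail for every p.*

**Theorem C.** *Let $F=A_1*\dots*A_m$, where m ≥ 2, the factors are nontrivial and finitely generated, and $|A_1|\ge3$. For every λ > 1/6, some finite set of relators satisfying C′(λ) over F defines an infinite quotient with property (T).*

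Thus the theorem of [MS] fails for every λ > 1/6 and every such choice of cubulable factors.

The group in Theorem A depends on d. We do not decide whether it is CAT(0) or residually finite. A hyperbolic group that is not CAT(0) was recently constructed by other means [OAI].

**The idea.** Take a very large generating set S. We select polynomially many words of length at most n and make each of them equal to a word of length $O(\log^2 n)$. Under C(p), one relator per word does this, since a piece may be arbitrarily long. Under C′(1/6+ε) we use a spiral of hexagons whose sizes vary slowly. The selected words include all random walks in a pairwise independent family of small subsets of S. These walks imitate the walk on all of S. In the absence of a fixed point they must travel a distance of order $\sqrt n$, and the relations prevent this.

The use of n-step energies to find fixed points comes from Gromov and Silberman [Gro]; see also [IKN]. Pairwise independent sampling, and reusing one sample at every step of a walk, are ideas from derandomization [CG, NZ]. For spaces of bounded dimension we combine Helly's theorem, as in [Fa], with the growth of circumradii, as in [BF].

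## 2. Conventions and quoted results

Let R be a finite set of cyclically reduced words, and let R\* be the set of cyclic permutations of these words and their inverses. A *piece* is a common initial segment of two distinct elements of R\*. The conditions are those of [LS, Ch. V].

- C′(λ): a piece that begins r ∈ R\* has length less than λ|r|.
- C(p): no element of R\* is a product of fewer than p pieces.
- T(4): if $r_1,r_2,r_3\in R^*$ and no two are mutually inverse, then one of $r_1r_2$, $r_2r_3$, $r_3r_1$ is reduced.

If all relators are positive words then T(4) holds, because two of any three elements of R\* have the same sign.

In proving Theorem A we may assume λ ≤ 1/5 in (a), λ ≤ 1/3 in (b), and p ≥ 7 in (c). Then 𝒞 implies C(6) or C(4)–T(4).

Call R *irredundant* if different choices of relator, starting point and direction give different elements of R\*. In particular, no relator is then a proper power.

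**(F1)** An irredundant C(6) or C(4)–T(4) presentation has an aspherical presentation complex [LS, Hu].

Let Γ be a finite oriented graph, possibly disconnected, with edges labelled by a finite set S. The labelling is *reduced* if distinct edges with the same label never have the same initial vertex or the same terminal vertex. A *graphical piece* is a path whose label is also the label of a different path.

**(F2)** Suppose the labelling is reduced, and no nontrivial cyclically reduced closed path is a concatenation of fewer than seven graphical pieces. Then ⟨S | labels of closed paths in Γ⟩ is hyperbolic [Gru].

We write |x−y| for distance in any metric space. In a complete CAT(0) space, a random point Y with finitely many values has a *barycentre* b(Y), the unique minimizer of $z\mapsto\mathbb E|z-Y|^2$.

**(F3)** For all such random points Y, Y′ and all points z [St],
$$\mathbb E|z-Y|^2\ge |z-b(Y)|^2+\mathbb E|Y-b(Y)|^2,\qquad |b(Y)-b(Y')|\le\mathbb E|Y-Y'|.$$

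The *dimension* of a CAT(0) space means the supremum of the covering dimensions of its compact subsets.

**(F4)** In a complete CAT(0) space of dimension at most d, finitely many closed convex sets have a common point provided every d+1 or fewer of them do [Kl, Iv].

**(F5)** A countable group has property (T) if every isometric action on a real Hilbert space has a fixed point [BHV, §2.12].

## 3. Templates

Fix 𝒞 and an integer h ≥ 2. A *template* consists of:

- a finite simply connected 2-complex Δ with oriented edges and at least one face, whose faces are attached along distinct embedded cycles;
- an embedded directed edge path P;
- an edge path Q with the same initial and terminal vertices as P.

The edges of P are *public* and all other edges are *private*. A *private arc* is an embedded path of private edges whose interior vertices have valence two. A *window* is a private arc of length h. An *overlap* of a face Φ is a subpath of ∂Φ that either contains no window or is also a subpath of the boundary of another face.

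The template is *admissible* if the following hold.

- **(T1)** Every nontrivial cyclically reduced closed path, read cyclically, contains a private arc of length 7h.
- **(T2)** In cases (a) and (b), every overlap of a face Φ is shorter than λ|∂Φ|. In case (c), ∂Φ is not a concatenation of fewer than p overlaps.
- **(T3)** In cases (b) and (c), every face boundary is a directed cycle.

We shall use the following observation.

**(∗)** If a closed path containing a private arc of length jh is cut into fewer than j subpaths, then one of them contains a window.

Indeed, the cut points divide the arc into at most j parts.

**Lemma 3.1.** *There is K = K(𝒞,h) such that for every n ≥ 1 there is an admissible template with |P| = n and $|Q|\le K\log^2(n+1)$.*

*Proof.* In case (c), take a single face bounded by a directed cycle PU with |U| = ph, and let $Q=U^{-1}$. This is admissible by (∗).

Now put m = 6 in case (a) and m = 4 in case (b), so that mλ > 1. Choose δ > 0 and then an integer ℓ ≥ 7h with
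$$\frac{e^{4\delta}+(2h+1)/\ell}{m(1-1/\ell)}<\lambda. \tag{1}$$
For n below any fixed bound, a single face PU with U long enough is admissible, since its overlaps have length at most n+2h. So we may assume that n is large.

*The spiral.* Tile the plane by regular m-gons of side 1, with one tile centred at the origin and having a vertex on the positive real axis. Remove the interior of this tile. Let Y be the universal cover of what remains, with the lifted tiling and length metric. Polar coordinates identify Y with
$$\{(\varrho,\varphi)\in\mathbb R^2:\ \varrho\ge\varrho_0(\varphi)\},$$
where $1/2\le\varrho_0\le1$. The function ϱ is 1-Lipschitz on Y and φ is 2-Lipschitz.

Tiles of Y have diameter at most 2 and project injectively to the plane. Two distinct tiles share at most one side, and each tile has at most one side in ∂Y.

If m = 4, colour the plane tiling as a chessboard. Orient the edges anticlockwise around black tiles, hence clockwise around white ones, and lift this orientation. Then all tile boundaries and the line ∂Y are directed. If m = 6, orient the edges in any way that makes ∂Y directed.

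Let M be the least positive multiple of 2π with $e^{\delta(M-1)}\ge n$. Thus M = O(log n). Let $P_0$ be the arc of ∂Y on which |φ| ≤ M. It has mM/π ≤ 2M edges. Define
$$f=\max\{0,\ M-\max(\varrho,|\varphi|)\}.$$
This function varies by at most 4 on each tile. It is at least M−1 at the midpoint of an edge of $P_0$ adjacent to φ = 0.

Join the endpoints of $P_0$ by the curve γ that runs radially out to ϱ = M, then along ϱ = M, then radially back. It has length at most $2M+2M^2$, and f vanishes on it.

A curve of length 1 in Y meets a bounded number of tiles: its projection does, and φ varies by a bounded amount on the tiles it meets. So γ meets $O(M^2)$ tiles. Their union has connected 1-skeleton. Hence the endpoints of $P_0$ are joined by an edge path $Q_0$ with $O(M^2)$ edges, on which f ≤ 4.

Take a finite connected union of tiles containing $P_0\cup Q_0$, and add the bounded components of its complement in the (ϱ,φ)-plane. The result is a finite simply connected subcomplex $\Delta_0$ of Y.

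*Subdivision.* For t ∈ [0,δ] and an edge e of $\Delta_0$, put
$$\omega_t(e)=\ell\exp\bigl(t\,f(\text{midpoint of }e)\bigr).$$
The sum of these weights over $P_0$ is at most 2Mℓ ≤ n when t = 0, and at least n when t = δ. Fix t for which the sum equals n.

Round each weight up or down to an integer, keeping the sum over $P_0$ equal to n. Subdivide each edge into that many edges, with the inherited orientation. This gives Δ, P and Q, with
$$|P|=n,\qquad |Q|\le(\ell e^{4\delta}+1)\,|Q_0|=O(\log^2n).$$

*Admissibility.* Each edge of $\Delta_0$ outside $P_0$ has become a private arc of length at least ℓ ≥ 7h. A nontrivial cyclically reduced closed path cannot lie in P, so it traverses one of these arcs. This is (T1). Condition (T3) holds by construction.

For (T2), let ω ≥ ℓ be the least weight of a side of a face Φ. Then |∂Φ| ≥ m(ω−1), and each side has length at most $e^{4\delta}\omega+1$. A path shared with another face lies in one side. A subpath of ∂Φ with no window contains no whole private side, and Φ has at most one public side. So every overlap has length at most $e^{4\delta}\omega+1+2h$. By (1) this is less than λ|∂Φ|. ∎

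## 4. Presentations with prescribed shortcuts

Let $S=\{s_i: i\in\mathbb Z/N\}$. Let τ be the shift $s_i\mapsto s_{i+1}$, acting letter by letter on words.

**Proposition 4.1.** *Fix 𝒞 and an integer ν ≥ 2. There is K such that the following holds for every n and all N ≥ N₀(𝒞,ν,n).*

*Let W be a τ-invariant set of nonempty positive words of length at most n, with $N<|W|\le N^\nu$. Then there are disjoint nonempty finite sets $R_w$, for w ∈ W, consisting of words of length at least 28ν and satisfying $R_{\tau w}=\tau R_w$, such that:*

1. *$R=\bigcup_w R_w$ is irredundant and satisfies 𝒞. The presentation ⟨S | R⟩ is aspherical, and its group is infinite, torsion-free and hyperbolic.*
2. *Modulo the relators in $R_w$, the word w equals a word of length at most $K\log^2(n+1)$.*

The constant K does not depend on n or N, which is essential later.

*Proof.* Put h = 4ν and take K from Lemma 3.1. Fix an admissible template for each length 1,…,n, and let J bound their numbers of edges. Then J is independent of N.

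Every τ-orbit in W has N elements. Choose a set $W_0$ of orbit representatives, so $|W_0|\le N^{\nu-1}$. For $w\in W_0$, take a copy $\Delta_w$ of the template with |P| = |w|, and label P by w.

We shall label the private edges of each $\Delta_w$ by elements of S. We then define $\Delta_{\tau^aw}$ to be a copy of $\Delta_w$ with all labels shifted by a. Let Γ be the disjoint union of the 1-skeleta of all $\Delta_w$, w ∈ W.

**Claim.** *The labels can be chosen so that Γ is reduced and the label of each window is carried by no other path in Γ.*

Choose the private labels in $\Delta_w$, $w\in W_0$, independently and uniformly. For each w, consider the event that its private labels are pairwise distinct and do not occur in w. It has probability at least $1-J^2/N\ge1/2$.

Condition on all these events. They are independent, so the probability of any event depending on at most two of the $\Delta_w$ grows by a factor of at most 4. After conditioning, only public edges can repeat a label within a component. Since P is embedded and directed, Γ is reduced.

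Suppose a window $\alpha=e_1\cdots e_h$ has the same label as a different path β. The label is a reduced word, so β does not backtrack. After shifting, α lies in $\Delta_w$ and β lies in $\Delta_{\tau^aw'}$, with $w,w'\in W_0$.

Let $e'_1\cdots e'_h$ be the path in $\Delta_{w'}$ corresponding to β. Write $s_{X(e)}$ for the label of an edge e. For each i, the edges $e_i$ and $e_i'$ are both traversed forwards or both backwards, and
$$X(e_i)=X(e'_i)+a. \tag{2}$$
If $e_i=e'_i$ for some i, then w = w′ and a = 0. The interior vertices of α have valence two, so this forces α = β. Hence $e_i\ne e_i'$ for every i.

Fix data of this kind. We bound the probability of (2) before conditioning. Form an auxiliary graph by joining $e_i$ to $e_i'$ for each i. Every component has at least two vertices. Choose a root in each component, outside $\{e_1,\dots,e_h\}$ when possible. At least h/2 of the distinct private edges $e_i$ are then not roots, and (2) determines their labels from those of the roots. So (2) has probability at most $N^{-h/2}=N^{-2\nu}$.

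There are at most $N^{2\nu-1}(2J)^{2h}$ choices of w, w′, a and the two paths. The conditional probability of failure is therefore at most $4(2J)^{2h}/N$. This is less than 1 for large N, which proves the claim.

In a reduced graph, two paths with the same label coincide if they agree at one position. The claim therefore gives:

**(∗∗)** No graphical piece contains a window.

Let $R_w$ contain one boundary word for each face of $\Delta_w$, chosen τ-equivariantly. In cases (b) and (c), read the boundary in its positive direction. These words are cyclically reduced, and by (T1) they have length at least 7h = 28ν.

Since $\Delta_w$ is simply connected, the label of every closed path in it is a consequence of $R_w$. Applied to $PQ^{-1}$, this gives statement 2. It also shows that G = ⟨S | R⟩ is the group defined by Γ. By (T1), (∗), (∗∗) and (F2), G is hyperbolic.

Every face boundary contains a window, whichever starting point and direction are chosen. By (∗∗), R is irredundant.

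A piece of R is the common label of initial subpaths α and β of two different based, directed face boundaries. If α ≠ β, they contain no window, by (∗∗). If α = β, the two faces are different. In both cases α is an overlap. Now (T2) and (T3) show that R satisfies 𝒞.

By (F1) the presentation complex is aspherical, so G is torsion-free. Its Euler characteristic is 1−N+|R| ≥ 2, so it is not contractible. Hence G is nontrivial, and therefore infinite. ∎

## 5. Shortcuts force fixed points

Fix integers d,n ≥ 1, put $k=4n^4$, and let N ≥ k be prime. For α,β ∈ ℤ/N, define the *block*
$$B(\alpha,\beta)=(s_\alpha,\ s_{\alpha+\beta},\ \dots,\ s_{\alpha+(k-1)\beta}).$$
If (α,β) is uniformly random, the k entries of the block are uniform in S and pairwise independent.

Let W(d,n,N) be the set of nonempty positive words of length at most n that either have all their letters in one block or involve at most d+1 distinct letters. This set is τ-invariant, and
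$$|W(d,n,N)|\le n\bigl(N^2k^n+N^{d+1}(d+1)^n\bigr). \tag{3}$$

**Proposition 5.1.** *Let G be a quotient of the free group on S on which τ induces an automorphism. Suppose every word of W(d,n,N) equals in G a word of length at most L, where $8L\le\sqrt n$. Then every isometric action of G on X has a fixed point, in each of the following cases:*

- *(i) X is a real Hilbert space or a Hadamard manifold;*
- *(ii) X is a complete CAT(0) space of dimension at most d.*

### Proof of (i)

For x ∈ X and a block B, put
$$D(x)^2=\frac1N\sum_{s\in S}|sx-x|^2,\qquad D_B(x)^2=\frac1k\sum_{s\in B}|sx-x|^2,$$
where entries of B are counted with multiplicity. Both D and $D_B$ are 2-Lipschitz. For a real quantity depending on B, let ‖·‖ denote its $L^2$ norm over uniformly random (α,β). Then $\|D_B(x)\|=D(x)$ for each fixed x.

We shall show that for every x there is x′ with
$$D(x')\le\tfrac12D(x),\qquad |x'-x|\le nD(x). \tag{4}$$
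Iterating (4) gives a Cauchy sequence whose limit is fixed by G.

Let μ be the law of an element of G that is the identity with probability 1/2 and a uniform element of S otherwise. Define $\mu_B$ in the same way, using a uniform entry of B. Let Ax and $A_Bx$ be the barycentres of gx for g ∼ μ and $g\sim\mu_B$ respectively. By (F3), the maps A and $A_B$ are 1-Lipschitz, and |Ax−x| ≤ D(x)/2.

**Step 1: a random block approximates one averaging step.** For each fixed z,
$$\bigl\|\,|A_Bz-Az|\,\bigr\|\le\frac{D(z)}{2\sqrt k}. \tag{5}$$

Put o = Az. Let $\log_o:X\to T_oX$ be the inverse of the exponential map; in Hilbert space, $\log_o y=y-o$. This map is 1-Lipschitz.

For a random point Y, the function $y\mapsto\mathbb E|y-Y|^2$ has second derivative at least 2 along unit speed geodesics. Its gradient at o is $-2\,\mathbb E\log_oY$, and its gradient at b(Y) vanishes. Hence
$$|b(Y)-o|\le|\mathbb E\log_oY|.$$
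Since o is the barycentre of gz for g ∼ μ, we also have $\mathbb E_{g\sim\mu}\log_o(gz)=0$. Writing $v_s=\log_o(sz)-\log_oz$, we obtain
$$|A_Bz-o|\le\frac12\,\Bigl|\frac1k\sum_{s\in B}v_s-\frac1N\sum_{s\in S}v_s\Bigr|.$$
By pairwise independence, the mean square of the right side is at most $\frac1{4k}\cdot\frac1N\sum_s|v_s|^2$. As $|v_s|\le|sz-z|$, this proves (5).

**Step 2: the same block approximates n steps.** Fix x, and put $x_j=A^jx$ and $y_j=A_B^jx$. Only $y_j$ depends on B.

Since A is 1-Lipschitz, $|x_j-x|\le jD(x)/2$. It follows that $D(x_j)\le(j+1)D(x)$. Since $A_B$ is 1-Lipschitz,
$$|y_{j+1}-x_{j+1}|\le|y_j-x_j|+|A_Bx_j-Ax_j|.$$
Apply (5) at the points $x_j$, which do not depend on B, and sum. For j < n this gives
$$\bigl\|\,|y_j-x_j|\,\bigr\|\le\frac{j(j+1)}{4\sqrt k}D(x)\le\frac18D(x). \tag{6}$$

**Step 3: a walk in a block spreads out.** Fix B. Let $g_1,\dots,g_n$ be independent with law $\mu_B$, and put
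$$a_j=\mathbb E\,|x-g_n\cdots g_{j+1}y_j|^2\qquad(0\le j\le n).$$
The random point $g_{j+1}y_j$ has barycentre $y_{j+1}$. Condition on $g_{j+2},\dots,g_n$ and apply (F3) with $z=(g_n\cdots g_{j+2})^{-1}x$. We get
$$a_j-a_{j+1}\ \ge\ \frac1k\sum_{s\in B}\frac{|y_j-y_{j+1}|^2+|sy_j-y_{j+1}|^2}{2}\ \ge\ \frac14D_B(y_j)^2.$$
Summing over j gives
$$\sum_{j<n}D_B(y_j)^2\le4\,\mathbb E\,|g_n\cdots g_1x-x|^2. \tag{7}$$

**Step 4: the relations bound the spread.** Let w ∈ W(d,n,N) equal $t_1\cdots t_l$ in G, where $t_i\in S^{\pm1}$ and l ≤ L. Since τ is an automorphism,
$$|\tau^a(w)x-x|\le\sum_{i=1}^l|\tau^a(t_i)x-x|.$$
As a ranges over ℤ/N, each summand has root mean square D(x). Hence
$$\frac1N\sum_a|\tau^a(w)x-x|^2\le L^2D(x)^2.$$

Now let B be random. After deleting the identity steps, the word $g_n\cdots g_1$ is empty or belongs to W(d,n,N), and its law is τ-invariant. Averaging (7) over B therefore gives
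$$\sum_{j<n}\|D_B(y_j)\|^2\le4L^2D(x)^2.$$
So some j < n satisfies $\|D_B(y_j)\|\le 2LD(x)/\sqrt n\le D(x)/4$. For this j, (6) yields
$$D(x_j)=\|D_B(x_j)\|\le\|D_B(y_j)\|+2\bigl\|\,|y_j-x_j|\,\bigr\|\le\tfrac12D(x).$$
Thus $x'=x_j$ satisfies (4). ∎

### Proof of (ii)

Let O be a finite set with circumcentre c and circumradius ρ [BH, II.2.7]. For any point y, the CAT(0) inequality at the midpoint of [c,y] gives
$$|y-c|^2\le2\Bigl(\max_{z\in O}|y-z|^2-\rho^2\Bigr). \tag{8}$$

Fix x and put $\eta=\max_s|sx-x|$. For s ∈ S, the set
$$C_s=\{y:\ |y-x|\le L\eta,\ \ |sy-y|\le\eta/2\}$$
is closed and convex. We show that any d+1 of these sets meet.

Let T ⊂ S have at most d+1 elements. Let $O_j$ be the set of points wx, where w is a possibly empty positive word in T of length at most j. Let $c_j$ and $\rho_j$ be its circumcentre and circumradius.

By hypothesis $\rho_n\le L\eta$. So some j < n has $\rho_{j+1}^2-\rho_j^2\le L^2\eta^2/n$. For s ∈ T, both $O_j$ and $sO_j$ lie in $O_{j+1}$. Apply (8) to each of these two sets with $y=c_{j+1}$. This gives
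$$|sc_j-c_j|\le 2\sqrt2\,L\eta/\sqrt n\le\eta/2.$$
Also $|c_j-x|\le\rho_j\le L\eta$, because $x\in O_j$. So $c_j\in C_s$ for every s ∈ T.

By (F4), all the sets $C_s$ have a common point. It lies within Lη of x, and its maximal displacement is at most η/2. Iterating gives a Cauchy sequence converging to a fixed point. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Choose the parameters in the following order.

1. Put ν = d+2 and take K from Proposition 4.1.
2. Choose n ≥ 2 so that $L=K\log^2(n+1)$ satisfies $1\le L\le\sqrt n/8$.
3. Choose a prime $N\ge\max(4n^4,N_0)$ so large that the right side of (3) is at most $N^\nu$.

The set W = W(d,n,N) has more than N elements, since it contains all positive words of length one or two. Proposition 4.1 gives an aspherical presentation satisfying 𝒞, whose group G is infinite, torsion-free and hyperbolic.

The set of relators is τ-invariant, and each word of W has length at most L in G. Proposition 5.1 gives the fixed point statements, and (F5) gives property (T). ∎

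*Proof of Corollary B.* At or below the stated constants, the groups are hyperbolic and cubulable [Wi]. They therefore have the Haagerup property [NR] and are linear over ℤ [Ag, HW]. A discrete group with both the Haagerup property and property (T) is finite. So statements 2–5 hold.

In all the remaining cases, take G from Theorem A. It is infinite and has property (T), so statements 2, 3 and 5 fail. Any homomorphism $G\to GL_n(\mathbb Z)$ gives an action on the Hadamard manifold $GL_n(\mathbb R)/O(n)$. This action fixes a point. The image is thus discrete and relatively compact, hence finite, and statement 4 fails. ∎

## 7. Free products: proof of Theorem C

We use small cancellation over free products as in [LS, V.9] and [MS, §2.1]. Lengths in F count syllables. We may assume λ ≤ 1/5.

Choose λ′ ∈ (1/6,λ), and then d so large that λ′+2/d < λ. Take the C′(λ′) presentation ⟨S | R⟩ constructed in Section 6. All its relators have length greater than d. Let Z be a finite generating set of F contained in the union of the factors. We may take N ≥ |Z|.

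**Spare relators.** Call a relator *spare* if it lies in $R_w$ for a one-letter word w. There are at least N spare relators. Let $G_0$ be the group obtained by omitting them from the presentation. The remaining relators form a τ-invariant set, and one-letter words already have length at most L. So Proposition 5.1 still applies, and $G_0$ has property (T). Choose distinct spare relators $r_z$, one for each z ∈ Z.

**Substitution.** Fix distinct nontrivial $a,a'\in A_1$ and a nontrivial $b\in A_2$. Fix a small rational ε ≤ 1/20, and let q be a large even integer with εq an integer. For s ∈ S, put
$$v_s=a_{s,1}\,b\,a_{s,2}\,b\cdots a_{s,q/2}\,b,\qquad a_{s,i}\in\{a,a'\}.$$
We can arrange that:

**(U)** No string of εq syllables occurs at two different positions in the words $v_s^{\pm1}$.

To see this, choose the $a_{s,i}$ independently and uniformly. A given coincidence imposes at least εq/2−1 equations, of which at most one has the same variable on both sides. The root argument of Section 4 bounds its probability by $2^{1-\varepsilon q/4}$. There are at most $(2Nq)^2$ pairs of positions, so (U) holds with positive probability for large q.

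Let θ be the homomorphism from the free group on S to F given by $s\mapsto v_s$. Put $\hat r=z\,\theta(r)$ if $r=r_z$, and $\hat r=\theta(r)$ for all other r ∈ R. Let H be the quotient of F by the elements $\hat r$.

The map θ induces a homomorphism $G_0\to H$. It is onto, because $z=\theta(r_z)^{-1}$ in H. So H has property (T).

**The small cancellation condition.** Replace each $\hat r$ by its cyclic reduction. Define the *core* of $v_s^{\pm1}$ by deleting 2εq syllables from each end.

By (U), reduction at a junction affects at most εq+2 syllables on either side, even at the junction containing z. So the cyclic word $\hat r$ consists of |r| cores, each of length (1−4ε)q, separated by gaps of length at most 4εq+1. In particular,
$$|\hat r|\ge(1-4\varepsilon)q|r|.$$

Consider a piece of $\hat r$ with at least three syllables. Deleting its first and last syllables leaves a string that occurs at two different positions in the cyclic relators and their inverses. Suppose that its occurrence in $\hat r$ contains exactly j whole cores.

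In the other occurrence, the place of each of these cores meets at most one gap. It therefore overlaps some core there in at least εq syllables. By (U), the two cores come from the same letter of $S^{\pm1}$ and are exactly aligned. Consecutive cores correspond to consecutive cores, because gaps are shorter than cores.

Since R is irredundant, the j corresponding letters form a piece of r. So j < λ′|r|, and the original piece has length at most
$$(\lambda'|r|+2)(q+1)+2.$$
Because λ′+2/d < λ, this is less than λ(1−4ε)q|r| once ε is small and q is large. Thus the symmetrized set of relators satisfies C′(λ) over F.

**The quotient is infinite.** We use the standard diagram argument of [LS, V.9]. A nontrivial cyclically reduced element of the kernel of F → H bounds a reduced diagram whose interior edges are labelled by pieces. As λ ≤ 1/5, interior regions have at least six edges.

By [LS, Theorem V.4.3], either the diagram has a single region, or some region meets the boundary in a connected arc and has at most three interior edges. So the element, read cyclically, contains at least $(1-3\lambda)|\hat r|-2$ consecutive syllables of some cyclic relator $\hat r^{\pm1}$. Since |r| ≥ 28ν, these include a whole core.

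By (U), no core has period two. Hence no nonzero power of ab lies in the kernel, and H is infinite. ∎
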